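\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\U}{\mathbb U}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf A directed scaling limit for Eulerian maps with large faces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
Planar Eulerian (face-bicolored) maps carry an oriented distance, which their mobiles record from one vertex only. We determine the scaling limit of the mutual oriented distances when black and white face degrees are both heavy-tailed, with exponents $a,b>1$ such that $a+b<3$. In a Boltzmann map conditioned to be large, with $V$ vertices, the distances between uniform vertices divided by $V^{1/(a+b-1)}$ converge jointly, without extraction of a subsequence. The limit is a random directed metric space, built from a cascade of stable bridges, whose law depends only on $(a,b)$. It is not symmetric, and it is totally disconnected for the round-trip distance.

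\section{Introduction}

Mobiles are the labeled plane trees by which Bouttier, Di Francesco and Guitter \cite{BDG} encode \emph{planar Eulerian maps}, also called hypermaps. These are connected graphs embedded in the sphere, with black and white faces, such that each edge borders one face of each color. Keeping the black face on the right orients every edge. The length $d(x,y)$ of a shortest oriented path from $x$ to $y$ is the \emph{oriented distance}. It obeys the triangle inequality but is not symmetric. Ordinary maps with their graph distance are the case where all black faces have degree $2$.

The labels of a mobile are the distances from one root vertex, so that counting mobiles gives the statistics of these distances. For bounded face degrees this count was completed by Berg\`ere, Eynard, Guitter and Oukassi \cite{BEGO}, who wrote the generating functions as ratios of determinants and raised the question of unbounded degrees. Albenque and Bouttier \cite{AB} have since developed a decomposition of Eulerian maps along oriented geodesics.

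Behind these formulas lies a geometric question: what does a large random Eulerian map look like when all distances are taken into account? Ordinary maps with small faces converge to the Brownian sphere \cite{LG,Mi13}. For bipartite maps with heavy-tailed face degrees, subsequential limits were obtained in \cite{LGM}, and their uniqueness was proved by Curien, Miermont and Riera \cite{CMR}. For Eulerian triangulations, Carrance \cite{Car} showed that the oriented distance is asymptotically proportional to the graph distance, so the orientation disappears in the limit. Limits which retain an orientation have been studied in another model, that of bipolar-oriented maps. There the exponents are known \cite{BG,BGW}, and tightness of longest path lengths is proved in \cite{BGS}, which leaves uniqueness open.

We show here that the orientation of Eulerian maps survives when the faces of \emph{both} colors are large. In the regime considered, the labels around black and white faces are walks attracted to stable laws of indices $a$ and $b$, where
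\begin{equation}\label{eq:range}
a>1,\qquad b>1,\qquad a+b<3,\qquad\text{and we set}\quad \omega=a+b-1 .
\end{equation}
Take a Boltzmann map conditioned to have $V\ge n$ vertices, and independent uniform vertices $x_1,x_2,\dots$ in it. We prove (i) that the array $V^{-1/\omega}d(x_i,x_j)$ converges in law as $n\to\infty$, which is the directed form of Gromov-weak convergence \cite{GPW}; (ii) that, up to an explicit scale factor, the limit depends only on $(a,b)$; (iii) that the limiting distance is not symmetric, even up to a deterministic constant; and (iv) that the limiting space is totally disconnected.

The main difficulty is to recover all distances from a mobile which displays only those from the root. We show that, in the limit, it suffices to respect the orientation of the edges lying between two large faces. Several of our tools have precedents. Labelings with several sources and delays are due to Miermont \cite{Mi09}; see \cite{BFG} for related bijections, and \cite{Mi13,CMR} for their use in uniqueness proofs. Our cascade is of the same kind as those of \cite{CCM,BCR}. The renewal structure of a set left uncovered by random intervals goes back to \cite{FFS}.

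The plan is the following.

Section~\ref{sec:mob} deals with mobiles. We recall their construction in Section~\ref{sec:constr}, define our weights in Section~\ref{sec:enum}, and view mobiles as branching processes in Section~\ref{sec:branch}. Section~\ref{sec:casc} gives their scaling limit, first for half-mobiles and then for the mobile of a large map.

Section~\ref{sec:main} proves the main result, Theorem~\ref{th:main}. In Section~\ref{sec:gates} we define an approximate distance which involves finitely many faces. We show that it is close to the true distance in Section~\ref{sec:two}, and that it converges in Sections~\ref{sec:contact} and~\ref{sec:concl}.

In Section~\ref{sec:app} we exhibit weights for every pair $(a,b)$ in the range \eqref{eq:range}, and prove (iii) and (iv). Section~\ref{sec:end} lists open questions. Two technical proofs are placed in the appendices.

\section{Mobiles}\label{sec:mob}

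\subsection{From labeled maps to mobiles}\label{sec:constr}

A \emph{labeling} of an Eulerian map is an integer function $Z$ on its vertices, taken up to an additive constant, such that every edge $e$ has a \emph{drop}
\[
j(e)=Z(\text{tail of }e)-Z(\text{head of }e)\ \ge -1 .
\]
Edges of drop $-1$ are \emph{rising}. A \emph{source} is a vertex at which no rising edge ends.

The \emph{mobile} is drawn by the rules of \cite{BDG}. It has a black or white \emph{node} in each face, and a \emph{labeled node} at each vertex other than the sources. For a non-rising edge we draw the dual edge, called \emph{flagged}. For a rising edge we draw a \emph{regular} edge from its head to the white node on its left, and we attach a \emph{bud} to the black node on its right. Each edge of the mobile inherits a drop, a head and a tail from the corresponding edge of the map.

\begin{lemma}\label{lem:mob}
The mobile is connected, and each of its faces contains exactly one source. Together with its buds and drops, it determines the labeled map.
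\end{lemma}

\begin{proof}
The regular edges cut the neighborhood of a labeled node into \emph{sectors}, and exactly one rising edge ends in each sector. Count a source as one sector. The rising edges then form a forest on the sectors, with one tree rooted at each source, and this forest does not cross the mobile. Each face of the mobile contains a sector, hence a source.

Suppose that there are $q$ sources. By Euler's formula for the map, the number of nodes of the mobile minus its number of edges is $2-q$. If it has $c$ components, it therefore has $q+c-1$ faces. Hence $c=1$ and each face contains one tree of the forest.

Now go around such a tree, climbing along the black side of its edges and descending along their white side. Up steps correspond to buds and down steps to regular edges, in their cyclic order around the face of the mobile. So buds and regular edges are paired as parentheses. This pairing and the flagged edges tell how to glue the faces of the map.
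\end{proof}

For a map pointed at a vertex $v_0$ we take $Z=d(v_0,\cdot)$. The only source is $v_0$, the mobile is a tree, and we call the tour used above the \emph{contour}. Read against the orientation, the labels around a face form a closed walk whose steps are the drops, a bud counting as a step $-1$. By \cite{BDG} (see also \cite[Theorem 2.1]{BEGO}), every decorated tree in which these walks close up is the mobile of a unique pointed map. The contour runs through white walks forwards and through black walks backwards. At a step $-1$ of a white walk, it visits the subtree of the labeled node before descending.

\subsection{Enumeration and stable weights}\label{sec:enum}

Give a weight $g_k\ge0$ to each white face of degree $k$, and $\tilde g_k\ge0$ to each black one. Cutting a mobile at an edge of drop $j\ge-1$ gives two \emph{half-mobiles}. The one rooted at a white node has \emph{type} $\circ_j$. The other has type $\bullet_j$; its root is black if $j\ge0$ and labeled if $j=-1$. Let $\alpha_j$ and $\beta_j$ be their total weights, and put $L=\alpha_{-1}$, $R=\beta_{-1}$ and
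\[
X(z)=z+\sum_{j\ge0}\alpha_jz^{-j},\qquad Y(z)=\frac Rz+\sum_{j\ge0}\beta_jz^j .
\]
Decomposing at the root gives, as in \cite{BDG,BEGO},
\begin{equation}\label{eq:system}
\begin{gathered}
\alpha_j=\sum_kg_k[z^{-j}]Y^{k-1}\quad(j\ge-1),\qquad
\beta_j=\sum_k\tilde g_k[z^{j}]X^{k-1}\quad(j\ge0),\\
R=1/(1-L).
\end{gathered}
\end{equation}
We write $x_*=X(1)$ and $y_*=Y(1)$.

\begin{definition}\label{def:stable}
The weights are \emph{$(a,b)$-stable} if all $\alpha_j,\beta_j$ are finite, if
\begin{equation}\label{eq:crit}
\sum_{j\ge0}j\alpha_j=1,\qquad \sum_{j\ge0}j\beta_j=R,
\end{equation}
and if, for some positive constants $c_1,\dots,c_4$,
\begin{equation}\label{eq:tails}
\alpha_j\sim c_1j^{-1-a},\quad \beta_j\sim c_2j^{-1-b},\quad
g_ky_*^k\sim c_3k^{-1-a/b},\quad \tilde g_kx_*^k\sim c_4k^{-1-b/a}.
\end{equation}
\end{definition}

Condition \eqref{eq:crit} reads $X'(1)=Y'(1)=0$: the spectral curve $(X,Y)$ has a cusp. Placing it at $z=1$ is only a normalization, since the change $(g_k,\tilde g_k)\to(c^kg_k,c^{-k}\tilde g_k)$ preserves the weight of every map and dilates $z$. Stable weights are constructed in Section~\ref{sec:weights}. From now on we fix such weights, with $(a,b)$ as in \eqref{eq:range}. Note that $\max(a,b)<\omega<2$.

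We write $\br j=\max(j,1)$, and $C,c$ for positive constants which may change from line to line. Statements about white faces have black counterparts, with $a$ and $b$ exchanged and the same proofs.

\subsection{Mobiles as branching processes}\label{sec:branch}

Define two laws on $\{-1,0,1,\dots\}$ by $\mu(i)=[z^i]Y/y_*$ and $\tilde\mu(i)=[z^{-i}]X/x_*$. They are centered by \eqref{eq:crit}. Let $S$ be a walk with step law $\mu$ started at $0$, and $p_n(i)=\Pp(S_n=i)$. Gnedenko's local limit theorem states that
\[
\sup_i\big|n^{1/b}p_n(i)-q_1(i/n^{1/b})\big|\to0 ,
\]
where $q_t>0$ is the density at time $t$ of a centered $b$-stable process without negative jumps. Moreover, given $S_n=i_n$ with $i_n/n^{1/b}$ convergent, the rescaled walk converges to a stable bridge in the Skorokhod topology \cite{Lig}.

Consider a node $u$ of a half-mobile. Let $j_u$ be the drop of its parent edge and $z_u$ the label of the head of that edge. If $u$ is a face of degree $k$, its other edges give a walk of $k-1$ steps from $z_u+j_u$ to $z_u$, called \emph{the walk of $u$}. A half-mobile chosen proportionally to its weight is the following branching process.
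\begin{itemize}
\item A node $\circ_j$ has a walk with steps $\Delta_1,\dots,\Delta_{k-1}$, of sum $-j$, with probability
\begin{equation}\label{eq:law}
\alpha_j^{-1}g_k\,y_*^{k-1}\prod_t\mu(\Delta_t).
\end{equation}
Each step $i$ carries a child $\bullet_i$.
\item A node $\bullet_j$ with $j\ge0$ does the same with $\beta_j,\tilde g_k,x_*,\tilde\mu$. Each step $i\ge0$ carries a child $\circ_i$.
\item A node $\bullet_{-1}$ has $r$ children $\circ_{-1}$ with probability $L^r/R$.
\end{itemize}
We denote by $M(\sigma,\sigma')$ the mean number of children of type $\sigma'$ of a node of type $\sigma$.

The \emph{scale} $s_u$ of a node of degree $k$ is $k^{1/b}$ if it is white, $k^{1/a}$ if it is black, and $1$ if it is labeled. Fix $\omega'$ with $\max(a,b)<\omega'<\omega$. For a walk with steps $\Delta_t$, put
\[
G=\max_t|S_t-S_0|+\Big(\sum_t\br{\Delta_t}^{\omega'}\Big)^{1/\omega'} .
\]
For a face $u$, let $G_u$ be $s_u$ plus the value of $G$ on its walk. For a labeled node, let $G_u$ be one plus its number of children.

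\begin{proposition}\label{prop:walk}
Fix $\gamma\ge0$. For all $n\ge0$, $j\in\mathbb Z$ and $y\ge\br n^{1/b}$, a walk of $n$ steps satisfies
\begin{equation}\label{eq:E}
\E[G^\gamma;\,S_n=-j]\le C\br n^{-1/b}\,y^\gamma e^{-j/y}.
\end{equation}
For $0\le\theta\le2$ and $y\ge1$, a node $u$ of any type, with drop $j$, satisfies
\begin{equation}\label{eq:node}
\E[G_u^\theta]\le C\br j^\theta,\qquad \E[G_u^{\theta+\gamma};\,s_u\le y]\le Cy^\gamma\br j^\theta .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:mean}
The mean number $\phi(\sigma)$ of labeled nodes in a half-mobile of type $\sigma$ is finite and positive. As $j\to\infty$,
\begin{equation}\label{eq:cstar}
\phi(\circ_j)\sim\frac{c_*j^\omega}{a-1},\quad \phi(\bullet_j)\sim\frac{c_*j^\omega}{b-1},\qquad
c_*=\frac{(a-1)(b-1)\sin\pi a\,\sin\pi b}{\pi c_1c_2\sin\pi(a+b)} .
\end{equation}
For each $\theta\in(\omega,2)$ there are $\lambda<1$ and a function $f_\theta\asymp\br j^\theta$ of the type such that
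\begin{equation}\label{eq:lyap}
Mf_\theta\le\lambda f_\theta .
\end{equation}
\end{proposition}

These propositions are proved in Appendices~\ref{app:walk} and~\ref{app:mean}. We fix $\theta\in(\omega,2)$ for the rest of the paper.

\section{Stable cascades}\label{sec:casc}

\subsection{The limit of a half-mobile}

Choose $t>0$ with density proportional to $t^{-1-a/b}q_t(-1)$, take a $b$-stable bridge of duration $t$ from $1$ to $0$, and reparametrize it linearly by $[0,1]$. We call the result the \emph{white profile}. A change in the normalization of the stable process only multiplies $t$ by a constant, so the law of the profile depends only on $(a,b)$. The black profile is defined by exchanging $a$ and $b$. A profile has infinitely many jumps in each time interval, of distinct sizes.

The \emph{cascade} is indexed by the finite words $u$ of positive integers, with colors alternating between generations. Each $u$ has a drop $\mathsf j_u$, a height $\mathsf z_u$, and a walk equal to $\mathsf z_u$ plus $\mathsf j_u$ times an independent profile of its color. The $i$-th largest jump of this walk goes from $\mathsf z_{ui}$ to $\mathsf z_{ui}+\mathsf j_{ui}$, which defines the child $ui$. The root has height $0$ and a given drop $x$.

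We index a half-mobile in the same way, ranking children by decreasing drop and breaking ties by order of appearance. In the half-mobile rooted at $u$, let $V_u$ be the number of labeled nodes, $\underline z_u$ the smallest label on the walks, and $r_u$ the \emph{radius}, that is, the largest distance between such a label and $z_u$. Let $\U_N$ be the finite set of words of length at most $\log N$ with letters at most $N$.

\begin{proposition}\label{prop:casc}
Consider a half-mobile of type $\circ_j$ or $\bullet_j$, where $\ell\to\infty$ and $j/\ell\to x>0$.
\begin{enumerate}
\item[(i)] Jointly for all $u$, the walks divided by $\ell$ converge in law to those of the cascade. So do the minima $\underline z_u/\ell$ and the largest rescaled drop of a non-root node. Each $s_u/\ell$ is tight in $(0,\infty)$.
\item[(ii)] For every $\eps>0$,
\[
\lim_{N\to\infty}\limsup_{\ell\to\infty}\Pp\big(\exists u\notin\U_N:\ \max(j_u,s_u,r_u)>\eps\ell\big)=0 .
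\]
\item[(iii)] Jointly with (i), $V_u/(c_*\ell^\omega)$ converges to a function $\mathsf V_u$ of the cascade which does not involve the weights. Almost surely $\mathsf V_u>0$ and $\mathsf V_u=\sum_i\mathsf V_{ui}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A white root has degree $k$ with probability $\alpha_j^{-1}g_ky_*^{k-1}p_{k-1}(-j)$. By the local limit theorem and the bound \eqref{eq:E}, $k/j^b$ converges to the duration $t$ above. Given $k$, the walk is a bridge, so it converges together with its ranked jumps. Induction on the generation gives the convergence of all walks and the tightness of the scales.

The ranking implies $\br{j_{ui}}\le G_u\,i^{-1/\omega'}$. Hence, for $\gamma>\omega'$,
\begin{equation}\label{eq:rank}
\sum_{i>N}\br{j_{ui}}^\gamma\le G_u^\gamma N^{1-\gamma/\omega'} .
\end{equation}
A word outside $\U_N$ is too long or has a letter larger than $N$. By \eqref{eq:node}, \eqref{eq:lyap} and \eqref{eq:rank},
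\begin{equation}\label{eq:out}
\E\sum_{u\notin\U_N}\br{j_u}^\theta\le C\big(\lambda^{\log N}+N^{1-\theta/\omega'}\big)j^\theta .
\end{equation}
Next, $r_u\le2\sum_{m\ge0}\big(\sum_{|w|=m}G_{uw}^\theta\big)^{1/\theta}$. Minkowski's inequality gives, conditionally on the type of $u$,
\begin{equation}\label{eq:radius}
\E[r_u^\theta]\le C\br{j_u}^\theta .
\end{equation}
Now (ii) follows from \eqref{eq:node}, \eqref{eq:out}, \eqref{eq:radius} and Markov's inequality. It reduces the minima and the largest drop to finitely many walks, which completes (i).

For (iii), put $p=\theta/\omega\in(1,2)$. When the descendants $w$ of $u$ are revealed one at a time, $V_u-\phi(u)$ is a sum of martingale increments bounded by $CG_w^\omega$. The inequality $\E|\sum\zeta_i|^p\le2\sum\E|\zeta_i|^p$ for martingale increments \cite{vBE} gives
\begin{equation}\label{eq:vol}
\E|V_u-\phi(u)|^p\le C\br{j_u}^\theta .
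\end{equation}
Let $\mathbb L$ be the last generation of $\U_N$, and write
\[
V_\emptyset=\sum_{u\in\mathbb L}\phi(u)+\sum_{u\in\mathbb L}\big(V_u-\phi(u)\big)+\text{remainder}.
\]
The second sum has $p$-th moment at most $C\lambda^{\log N}j^\theta$. By \eqref{eq:rank} and $M\phi\le\phi$, the remainder has mean at most $|\U_N|+C(\log N)N^{1-\omega/\omega'}j^\omega$. By \eqref{eq:cstar}, the first sum divided by $c_*\ell^\omega$ converges to $\sum_{\mathbb L}\mathsf j_u^\omega$, divided by $a-1$ or $b-1$ according to the color. Letting $N\to\infty$ proves the convergence for the root, and the same argument applies to any $u$.

Additivity follows from \eqref{eq:rank} with $\gamma=\omega$. By \eqref{eq:vol} the means converge, so $\Pp(\mathsf V_u=0)<1$ for each color. Since every node has infinitely many children, this probability is $0$.
\end{proof}

By (ii) and Fatou's lemma, the radii in the cascade tend to $0$ uniformly outside $\U_N$ as $N\to\infty$. So the heights converge along each \emph{ray} (infinite word) $\xi$ to a label $\mathsf Z(\xi)$. By (iii), the $\mathsf V_u$ define a measure on the rays.

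\subsection{The mobile of a large map}

Let $\W$ be the measure which gives each pointed map its weight divided by its number of automorphisms. Let $V$ be the number of vertices. Our random map $\mathsf M_n$ has law $\W(\,\cdot\mid V\ge n)$. Given the underlying map, $v_0$ is a uniform vertex. When dealing with $\mathsf M_n$ we set
\[
\ell=(n/c_*)^{1/\omega}.
\]

Let $\Pp_j$ be the law of the mobile made of two independent half-mobiles of types $\circ_j$ and $\bullet_j$, joined by a \emph{root edge}. Let $\mathbf P_x$ be the law of two independent cascades of opposite colors with root drop $x$. Words and $\U_N$ now refer to both halves. We denote by $\mathsf V$ the total mass of the rays and by $\nu$ the normalized measure.

Root the mobile of $\mathsf M_n$ at a uniformly chosen edge of largest drop. Its law is proportional to
\begin{equation}\label{eq:mix}
\sum_{j\ge0}\alpha_j\beta_j\,\E_j\big[\ \cdot\ \chi\,\one_{V\ge n}\big],
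\end{equation}
where $\chi=1/r$ if the root edge is one of exactly $r$ edges of largest drop, and $\chi=0$ otherwise.

\begin{proposition}\label{prop:large}
We have $\W(V\ge n)\asymp\ell^{-\omega-2}$. The terms of \eqref{eq:mix} with $j\notin[\delta\ell,\ell/\delta]$ carry a fraction $O(\delta^{2\omega-2})$ of the mass. Consequently Proposition~\ref{prop:casc}, and any further convergence holding jointly with it under $\Pp_j$, hold for $\mathsf M_n$ with the limit law
\begin{equation}\label{eq:limlaw}
\mathbf P\ \propto\ \int_0^\infty dx\,x^{-\omega-3}\,\mathbf P_x\big(\ \cdot\ ;\ \text{the root drop is the largest},\ \mathsf V\ge1\big).
\end{equation}
\end{proposition}

\begin{proof}
Since $\alpha_j\beta_j\sim c_1c_2j^{-\omega-3}$, the terms with $j>\ell/\delta$ have mass $O((\delta/\ell)^{\omega+2})$.

For the small terms, count the mobiles having all drops at most $y$ and three distinct marked labeled nodes. Decompose them at the median of the three nodes in the tree. A labeled median contributes a finite amount. A white median of degree $k$ contributes at most
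\[
Ck^{-1}g_ky_*^k\,\E[G^{3\omega};\,S_k=0,\text{ all steps}\le y]
\le Ck^{-2+(3\omega-1-a)/b}e^{-cky^{-b}} .
\]
Here we used the Cauchy--Schwarz inequality, \eqref{eq:E}, and the bound $\Pp(S_k=0,\text{ all steps}\le y)\le Ck^{-1/b}e^{-cky^{-b}}$, obtained by conditioning on the first half of the walk. The sum over $k$ is $O(y^{2\omega-2})$, and black medians are similar. Taking $y=\delta\ell$ and dividing by the number of triples, which is at least $cn^3$, bounds the terms with $j<\delta\ell$ by $C\delta^{2\omega-2}\ell^{-\omega-2}$.

For the lower bound, root instead at a uniform edge of drop at least $\ell$. Under $\Pp_j$ with $j\sim x\ell$, the number of such edges is tight, and $\Pp_j(V\ge n)$ is bounded below if $x$ is large. Thus $\W(V\ge n)\ge c\ell^{-\omega-2}$.

In the cascade no other drop equals the root drop, and by scaling $\mathbf P_x(\mathsf V=1)=0$ for almost every $x$. The last assertion follows by dominated convergence.
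\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Reduced distances and gates}\label{sec:gates}

In a pointed map, give each edge the \emph{cost} $1+j(e)\ge0$. The least cost of an oriented path from $x$ to $y$ is the \emph{reduced distance}
\[
\hat d(x,y)=d(x,y)+Z(x)-Z(y).
\]
Since $\hat d(v_0,y)=0$, we have $\hat d(x,y)\le\hat d(x,v_0)$.

Let $\mathcal F$ be a set of faces. An edge is a \emph{gate} if both its faces are in $\mathcal F$. Let $\hat d_{\mathcal F}(x,y)$ be the least cost of a path which may use gates only forwards, at their cost, and may use all other edges in both directions for free. Then $\hat d_{\mathcal F}\le\hat d$. Also, $\hat d_{\mathcal F}$ satisfies the triangle inequality and increases with $\mathcal F$.

Fix a vertex $x$. For an integer $m$ with $0<m<\hat d(x,v_0)$, put
\[
U_m=\{v:\hat d(x,v)<m\}.
\]
Call $m$ \emph{good} if every edge with exactly one endpoint in $U_m$ is a gate. Let $B_{\mathcal F}(x)$ be the number of values of $m$ which are not good.

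\begin{lemma}\label{lem:gate}
For all $y$, we have $0\le\hat d(x,y)-\hat d_{\mathcal F}(x,y)\le1+B_{\mathcal F}(x)$.
\end{lemma}

\begin{proof}
Let $F(v)$ be the number of good $m$ with $v\notin U_m$. This function takes the same value at both ends of an edge which is not a gate. Along any oriented edge it increases by at most the cost, because $\hat d(x,\cdot)$ does. As $F(x)=0$, we get $\hat d_{\mathcal F}(x,y)\ge F(y)\ge\hat d(x,y)-1-B_{\mathcal F}(x)$.
\end{proof}

We write $\hat d_N$ and $B_N$ when $\mathcal F$ is the set of faces indexed by $\U_N$.

\subsection{Mobiles with two sources}\label{sec:two}

\begin{proposition}\label{prop:two}
Let $x$ be a uniform vertex of $\mathsf M_n$. For every $\eta>0$,
\[
\lim_{N\to\infty}\limsup_{n\to\infty}\Pp\big(B_N(x)>\eta\ell\big)=0 .
\]
\end{proposition}

\begin{proof}
\emph{The boundary of $U_m$ is the cycle of a mobile.} Normalize $Z(v_0)=0$. For $0<m<\hat d(x,v_0)$, consider the labeling
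\[
Z_m(v)=\min\big(Z(v),\ d(x,v)+Z(x)-m\big).
\]
Every vertex other than $v_0$ and $x$ is the head of a rising edge, namely the last edge of a geodesic realizing the minimum. The inequality $m>0$ makes $x$ a source, and $m<\hat d(x,v_0)$ makes $v_0$ a source. By Lemma~\ref{lem:mob} the mobile of $Z_m$ has two faces, hence a unique cycle, which separates $x$ from $v_0$. With its two faces ordered, it determines the map, $v_0$, $x$ and $m$.

Call this mobile \emph{thin} if some node of its cycle has scale at most $\eps\ell$, where $\eps\ell\ge1$. Suppose that it is not thin. Then the cycle has no labeled node, so it meets the map only by crossing non-rising edges. A vertex of $U_m$ is reached from $x$ by rising edges of $Z_m$, and any other vertex is so reached from $v_0$. Hence $U_m$ is the set of vertices on the side of $x$. Each edge with one endpoint in $U_m$ thus lies between two faces of scale larger than $\eps\ell$.

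The scale of a face does not depend on the labeling. By Proposition~\ref{prop:casc}(ii), all such faces are in $\U_N$ with probability close to $1$ when $N$ is large. So it suffices to show that the mean number of thin values of $m$ is at most a small multiple of $\ell$ when $\eps$ is small. Let $\Sigma$ be the total weight of the thin mobiles with $V\ge n$. That mean is at most $\Sigma/(n\W(V\ge n))\le C\ell^2\Sigma$. Fix $\theta'\in(\theta,2)$. We shall prove that, for $\eps<\delta$,
\begin{equation}\label{eq:thin}
\Sigma\le\frac C\ell\Big(\delta^{-1}(\eps/\delta)^{\theta'-\theta}+\delta^{\omega-1}\Big).
\end{equation}
Choosing first $\delta$ and then $\eps$ small will end the proof.

\emph{Opening the cycle.} Mark a white node of the cycle, of degree $k$ and scale $y=k^{1/b}$; black nodes are treated in the same way. Let $j,j'$ be the drops of its two edges on the cycle. Its other edges form two walks, of lengths $k_1+k_2=k-2$ and increments $i$ and $-j-j'-i$. The labels must close up along the cycle, so $i$ is determined by the rest of the mobile. Whatever its value, \eqref{eq:E} bounds the weight of the marked node and of its pendant half-mobiles by
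\begin{equation}\label{eq:marked}
g_ky_*^{k-2}\sum_{k_1+k_2=k-2}p_{k_1}(i)\,p_{k_2}(-j-j'-i)\le Ck^{-1}y^{b-a-2}e^{-(j+j')/y}.
\end{equation}
We used $\sum\br{k_1}^{-1/b}\br{k_2}^{-1/b}\le Ck^{1-2/b}$.

The rest of the mobile is a half-mobile of type $\bullet_{j'}$ from which a half-mobile of type $\circ_j$ has been removed. Its total weight is $\beta_{j'}T(\bullet_{j'},\circ_j)/\alpha_j$, where $T=\sum_{r}M^r$. We shall impose conditions on it by changing the kernel $T$. Suppose that $Tf_\vartheta\le Af_\theta$, with $\vartheta\in\{\theta,\theta'\}$. Since $\vartheta<1+a$ and $\theta>b$,
\[
e^{-j/y}/\alpha_j\le Cy^{1+a-\vartheta}f_\vartheta(\circ_j),\qquad
\sum_{j'}\beta_{j'}f_\theta(\bullet_{j'})e^{-j'/y}\le Cy^{\theta-b}.
\]
Summing over $j$ and $j'$, the weight of the marked mobiles is therefore at most
\begin{equation}\label{eq:cycle}
CA\,k^{-1}y^{-1+\theta-\vartheta}.
\end{equation}

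\emph{Thin cycles with a node of scale larger than $\delta\ell$.} Mark this node. Let $M_1$ be the mean matrix restricted to the event that the parent has scale at most $\eps\ell$. By \eqref{eq:node}, $M_1f_{\theta'}\le C(\eps\ell)^{\theta'-\theta}f_\theta$. By \eqref{eq:lyap} the same bound holds for $T=\sum_{r,r'}M^rM_1M^{r'}$, which counts every thin cycle at least once. Summing \eqref{eq:cycle} over $k>(\delta\ell)^b$ gives the first term of \eqref{eq:thin}.

\emph{Cycles whose nodes all have scale at most $\delta\ell$.} Mark a face of the cycle with the largest scale $y$, and bound $\one_{V\ge n}$ by $V/n$. Apart from the two sources, each vertex is a node $u$ of the cycle or hangs from one. Given the offspring of $u$, the mean number of these vertices is at most $CG_u^\omega$.

For the marked node, \eqref{eq:E} with $\gamma=\omega$ shows that this inserts a factor $Cy^\omega$ in \eqref{eq:marked}; this factor also covers the two sources. For the other nodes take $T=\sum_{r,r'}M^rM_2M^{r'}$, where $M_2$ is the mean matrix weighted by $G_u^\omega\one_{s_u\le y}$. By \eqref{eq:node}, $M_2f_\theta\le Cy^\omega f_\theta$. In both cases we obtain \eqref{eq:cycle} with $\vartheta=\theta$ and $A=Cy^\omega$. The total is at most
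\[
\frac Cn\sum_{k\le(\delta\ell)^b}k^{-1+(\omega-1)/b}\le C\delta^{\omega-1}/\ell ,
\]
which is the second term of \eqref{eq:thin}.
\end{proof}

\subsection{Contacts between large faces}\label{sec:contact}

To show that $\hat d_N/\ell$ converges, we must locate the gates. Those of nonnegative drop are edges of the mobile. The rising ones are not visible in the same way: two faces could touch in the limit without sharing an edge. We now rule this out. We work under $\Pp_j$ with $j/\ell\to x>0$.

Fix a finite tree of words $\mathcal T$ containing both roots. With probability tending to $1$ all its nodes are faces. The contour passes each edge of $\mathcal T$ twice, once at its head and once at its tail. These \emph{junctions} cut the contour into \emph{arcs}. An arc consists of a portion of the walk of a node of $\mathcal T$, decorated with the half-mobiles carried by its steps.

A \emph{contact} between a black arc $I$ and a white arc $J$ is a rising edge whose two sides are steps of the walks of $I$ and $J$. It \emph{encloses} the part of the contour running from its black side to its white side. The pair $(I,J)$ is \emph{proper} if at least one arc comes after $I$ and before $J$. In that case let $h_0$ be the smallest label on these intermediate arcs.

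Let $S'$ and $S$ be the walks of $I$ and $J$. Both start next to the intermediate arcs. We say that a walk \emph{sees} its own labels and those of the half-mobiles on its steps. By the pairing in Lemma~\ref{lem:mob}, a contact at level $h$ exists if and only if $h\le h_0$ and each walk makes a step from $h$ to $h-1$ before seeing any label below $h$. The half-mobile on that step counts as seen before it.

Let $\underline S_t$ be the smallest label seen by $S$ up to time $t$, and define
\[
\Gamma(I,J)=\inf_{t,t'}\Big(\max(S_t,S'_{t'})-\min(\underline S_t,\underline S'_{t'},h_0)\Big).
\]
A contact forces $\Gamma=0$. Ignoring the half-mobiles rooted outside $\U_N$ changes $\Gamma$ by at most their largest radius. What remains depends continuously on finitely many walks and minima. So, jointly with Proposition~\ref{prop:casc}, $\Gamma/\ell$ converges to the same functional $\mathsf\Gamma$ of the cascade.

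Consider now a \emph{free} decorated white walk, with independent steps of law $\mu$. Its \emph{piece} $h$ runs from its first visit to $h$ to its first visit to $h-1$. Let $h-\Lambda^\circ_h$ be the smallest label seen in this piece before the final descent. The $\Lambda_h^\circ$ are independent, have the same law, and vanish with positive probability. Define $\Lambda^\bullet_h$ in the same way, and set
\[
\Pi_\circ(m)=\prod_{0\le i<m}\Pp(\Lambda^\circ\le i),\qquad
\Pi_\bullet(m)=\prod_{0\le i<m}\Pp(\Lambda^\bullet\le i),\qquad \Pi=\Pi_\circ\Pi_\bullet .
\]

\begin{lemma}\label{lem:rv}
The functions $\Pi_\circ$ and $\Pi_\bullet$ vary regularly, with strictly negative indices $-\kappa_\circ$ and $-\kappa_\bullet$.
\end{lemma}

\begin{proof}
The ratio $\Pi_\circ(m+k)/\Pi_\circ(m)$ is the probability that the walk started at $0$ sees no label $\le-m-k$ before it hits $-k$. The smallest label seen up to that time, divided by $-k$, converges in law to a finite variable $\zeta$. Indeed the stopped walk converges, and so do the half-mobiles on its steps larger than $\eps k$. Among the first $Ak^b$ steps, the other half-mobiles satisfy $\E\sum r_u^\theta\le CA\eps^{\theta-b}k^\theta$ by \eqref{eq:radius}, so they are negligible as $\eps\to0$.

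The variable $\zeta$ is unbounded, because the minimum of a profile is. For all but countably many $t>1$, the ratio $\Pi_\circ(tm)/\Pi_\circ(m)$ thus tends to $\Pp(\zeta<t/(t-1))$, which lies in $(0,1)$ for $t$ near $1$. Convergence to a positive limit for a set of $t$ of positive measure implies regular variation \cite[Theorem 1.4.1]{BGT}. The index is negative because the limit is less than $1$.
\end{proof}

Put $\kappa=\kappa_\circ+\kappa_\bullet$ and, for two independent walks, $\Lambda_h=\max(\Lambda_h^\circ,\Lambda_h^\bullet)$. For any $h$, the set
\[
\mathcal R_h=\{m\ge1:\ \Lambda_{h-i}\le m-1-i\ \text{ for all }0\le i<m\}
\]
is a renewal set with $\Pp(m\in\mathcal R_h)=\Pi(m)$. If $\kappa<1$, Karamata's Tauberian theorem and the Dynkin--Lamperti theorem \cite[Section 8.6]{BGT} give:
\begin{equation}\label{eq:DL}
\begin{gathered}
\text{as $r\to\infty$, the first point of $\mathcal R_h$ after $r$, divided by $r$,}\\
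\text{converges to a law with a positive density on $(1,\infty)$.}
\end{gathered}
\end{equation}
We shall see in Section~\ref{sec:asym} that $\kappa<1$. For now we allow both cases.

\begin{proposition}\label{prop:contact}
We have
\[
\lim_{\eta\to0}\limsup_{\ell\to\infty}\Pp_j\big(\text{some proper pair has $\Gamma\le\eta\ell$ and no contact}\big)=0 .
\]
Hence the indicator that a proper pair has a contact converges to $\one_{\mathsf\Gamma=0}$, jointly with Proposition~\ref{prop:casc}. If $\kappa\ge1$, then $\mathsf\Gamma>0$ almost surely.
\end{proposition}

\begin{proof}
\emph{Reduction to independent bridges.} Fix the planar order of $\mathcal T$ and a proper pair $(I,J)$. Outside an event whose probability is small with $\delta$, the following hold. The drops of the edges of $\mathcal T$ lie in $[\delta\ell,\ell/\delta]$. The increments of the arcs are at most $\ell/\delta$ in absolute value. Their lengths, divided by $\ell^b$ or $\ell^a$ according to the color, lie in $[\delta,1/\delta]$.

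Sum over these data, and forget the constraint that the children in $\mathcal T$ have prescribed ranks. This gives an upper bound in which the arcs are independent decorated bridges. The total weight of the data is bounded in terms of $\delta$ and $\mathcal T$. Indeed, by \eqref{eq:law}, a white node with $r$ children in $\mathcal T$ contributes $O(\ell^{1-b}\,\ell^{-(r+1)}\,\ell^{-r(1+b)})$ for each of the $O(\ell^{b(r+1)+2r})$ choices of its data. It is thus enough to treat independent decorated bridges, uniformly in the data.

\emph{Reduction to free walks.} The minimum of a stable bridge is strictly below both its ends. So, outside an event whose probability is small with $\delta_1$:
\begin{itemize}
\item $h_0$ is at least $2\delta_1\ell$ below the starting points of $S$ and $S'$;
\item neither walk goes more than $\ell/\delta_1$ below its starting point;
\item during the last fraction $\delta_1$ of its duration, each walk is at least $\delta_1\ell$ above its past minimum.
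\end{itemize}
For $\eta<\delta_1$ these last fractions play no role in the event $\Gamma\le\eta\ell$, and we delete them. By the local limit theorem, what remains has a bounded density with respect to free walks. We may therefore fix $h_0$ and suppose that $S$ and $S'$ are independent free walks of fixed durations. Let $\underline h=\max(\min S,\min S')$ over these durations, and then continue both walks forever.

Put $r=\lfloor\eta\ell\rfloor$. Call a level $h\le h_0+r$ \emph{almost open} if neither walk sees a label below $h-r$ before its first visit to $h$. Let $H$ be the highest almost open level. If $\Gamma\le r$, then $H$ exists and $H\ge\underline h$. The event $H=h$ depends only on the pieces above $h$. So, given $H$, the pieces $H,H-1,\dots$ have their unconditioned law.

\emph{The case $\kappa<1$.} Let $m$ be the first point of $\mathcal R_H$ after $r$, and put $H'=H-m+1$. Then $H'\le H-r\le h_0$, and both walks step down from $H'$ before seeing a lower label. This is a contact unless $H'\le\underline h$. So if $\Gamma\le r$ and there is no contact, then for any $\delta_2>0$,
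\[
m>\delta_2\ell\qquad\text{or}\qquad \underline h\le H\le\underline h+\delta_2\ell .
\]
By \eqref{eq:DL}, the first event has a probability which vanishes as $\ell\to\infty$ and then $\eta\to0$.

On the second event, suppose for instance that $\underline h=\min S$. This level is independent of $S'$ and at least $\delta_1\ell$ below its starting point. The pieces of $S'$ above $\min S+\delta_2\ell$ see no label below $\min S-r$. This has probability at most
\[
\frac{\Pi_\bullet(\delta_1\ell)}{\Pi_\bullet(\delta_2\ell+r+1)}\ \longrightarrow\ \Big(\frac{\delta_2+\eta}{\delta_1}\Big)^{\kappa_\bullet}.
\]
We conclude by letting $\eta\to0$ and then $\delta_2\to0$.

\emph{The case $\kappa\ge1$.} Let $\mathcal N$ be the number of almost open levels which are at most $\ell/\delta_1+\ell$ below the start of $S$. For large $\ell$,
\[
\E\mathcal N\le C\ell\,\Pi(\delta_1\ell)/\Pi(r+1)\le C\ell\eta^\kappa .
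\]
Given that $H$ is at most $\ell/\delta_1$ below the start of $S$, the mean of $\mathcal N$ is at least
\[
\sum_{0\le i\le\ell}\frac{\Pi(i+r+1)}{\Pi(r+1)}\sim\ell\eta^\kappa\int_0^1\frac{dt}{(t+\eta)^\kappa}.
\]
The integral diverges as $\eta\to0$. Hence the probability of $\Gamma\le\eta\ell$ itself tends to $0$.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:concl}

Let $\partial\U_N$ be the set of words outside $\U_N$ whose parent is in $\U_N$. If $u\in\partial\U_N$ is a face, no edge bordering a face of its half-mobile is a gate. All vertices of this half-mobile are therefore equivalent, for $\hat d_N$, to the head of the parent edge of $u$. We may thus write $\hat d_N(u,u')$ for $u,u'\in\partial\U_N$.

\begin{lemma}\label{lem:dN}
Jointly for all $N$ and all $u,u'\in\partial\U_N$, and jointly with Proposition~\ref{prop:casc}, $\hat d_N(u,u')/\ell$ converges to a function $\hat{\mathsf D}_N(u,u')$ of the cascade which does not involve the weights. For each $N$ it takes finitely many values.
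\end{lemma}

\begin{proof}
Take $\mathcal T=\U_N\cup\{u,u'\}$. The gates are of two kinds: the edges dual to the edges of $\U_N$, including the root edge, and the contacts between arcs of nodes of $\U_N$. For two junctions $s,t$, write $s\to t$ if no such contact encloses $s$ without enclosing $t$. We claim that $s\to t$ if and only if $t$ can be reached from $s$ without gates of the first kind, and then at no cost.

If $s\to t$, follow the tree of rising edges from $s$ to $t$. The edges descended are those which enclose $s$ and not $t$, so none is a gate. The edges climbed have cost $0$. Conversely, suppose that a contact encloses $s$ and not $t$. Its dual edge and the path of $\U_N$ between its two faces form a closed curve. This curve crosses the tree of rising edges only at the contact, so it separates $s$ from $t$. The contact points to the side of $s$, and all other edges crossed are gates of the first kind. This proves the claim.

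It follows that $\hat d_N(u,u')$ is the minimum of $\sum_i(1+j(e_i))$ over the sequences $e_1,\dots,e_r$, $r\ge0$, of distinct edges of $\U_N$ such that
\begin{equation}\label{eq:chain}
\mathrm{head}(u)\to\mathrm{tail}(e_1),\quad \mathrm{head}(e_1)\to\mathrm{tail}(e_2),\quad\dots,\quad \mathrm{head}(e_r)\to\mathrm{head}(u').
\end{equation}
Here $\mathrm{head}(u)$ is the head of the parent edge of $u$. The contact of a pair which is not proper encloses only one junction. That junction leads from a black arc to a white arc, so it is a tail, and the contact has no effect on \eqref{eq:chain}.

By Proposition~\ref{prop:contact}, the rescaled minimum converges. The limit is given by the same formula, with the drops of the cascade as costs and the proper pairs with $\mathsf\Gamma=0$ as contacts.
\end{proof}

Each ray leaves $\U_N$ through one word of $\partial\U_N$, so we may view $\hat{\mathsf D}_N$ as a function of two rays. Like $\hat d_N$, it satisfies the triangle inequality and increases with $N$. Define
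\begin{equation}\label{eq:D}
\mathsf D(\xi,\xi')=\mathsf Z(\xi')-\mathsf Z(\xi)+\lim_{N\to\infty}\hat{\mathsf D}_N(\xi,\xi'),
\qquad D=\mathsf V^{-1/\omega}\,\mathsf D .
\end{equation}

By a \emph{directed metric measure space} we mean a triple $(\mathcal S,D,\nu)$ such that $D\ge0$ satisfies the triangle inequality, the \emph{round-trip distance} $D(\xi,\xi')+D(\xi',\xi)$ is a complete separable metric on $\mathcal S$, and $\nu$ is a Borel probability measure of full support.

\begin{theorem}[Main theorem]\label{th:main}
Let $a,b>1$ with $a+b<3$, and $\omega=a+b-1$. Under $\mathbf P$, formula \eqref{eq:D} defines a random directed metric measure space $(\mathcal S_{a,b},D,\nu)$ whose law depends only on $(a,b)$.

For any $(a,b)$-stable weights, let $x_1,x_2,\dots$ be independent uniform vertices of $\mathsf M_n$, and let $c_*$ be given by \eqref{eq:cstar}. Then, in the sense of finite-dimensional distributions,
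\[
\Big((c_*/V)^{1/\omega}\,d(x_i,x_j)\Big)_{i,j\ge1}\ \xrightarrow[n\to\infty]{}\ \big(D(\xi_i,\xi_j)\big)_{i,j\ge1},
\]
where, given the space, the $\xi_i$ are independent with law $\nu$. Jointly, $V/n$ converges to an independent variable with tail $t^{-(\omega+2)/\omega}$, $t\ge1$.
\end{theorem}

In particular, the limit is the same if we condition on $n\le V\le tn$ for any fixed $t>1$.

\begin{proof}
\emph{Convergence.} Let $u_i\in\partial\U_N$ be the root of the half-mobile containing $x_i$. By Propositions~\ref{prop:casc} and~\ref{prop:large}, the $u_i$ exist with probability tending to $1$, and they converge jointly to the words through which the $\xi_i$ leave $\U_N$. By Lemma~\ref{lem:gate},
\[
\big|d(x_i,x_j)-\big(z_{u_j}-z_{u_i}+\hat d_N(u_i,u_j)\big)\big|\le1+B_N(x_i)+2\max_{u\notin\U_N}r_u .
\]
Divide by $\ell$. The right side tends to $0$ in probability as $n\to\infty$ and then $N\to\infty$, by Propositions~\ref{prop:casc}(ii) and~\ref{prop:two}. For fixed $N$, the expression in the inner parentheses converges by Lemma~\ref{lem:dN}. These limits therefore form a Cauchy sequence in probability as $N\to\infty$. So $\mathsf D(\xi_i,\xi_j)$ is finite, and
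\[
\big(V/n,\ (d(x_i,x_j)/\ell)_{i,j}\big)\longrightarrow\big(\mathsf V,\ (\mathsf D(\xi_i,\xi_j))_{i,j}\big)
\]
in law. In particular $\mathsf D\ge0$ almost everywhere.

\emph{Independence and universality.} The law $\mathbf P_x$ is obtained from $\mathbf P_1$ by multiplying lengths by $x$ and masses by $x^\omega$, which leaves $D$ and $\nu$ unchanged. Take the total mass as the integration variable in \eqref{eq:limlaw}. We find that it is independent of $(D,\nu)$ and has the stated tail. The law of $(D,\nu)$ is its law under $\mathbf P_1$ biased by $\mathsf V^{(\omega+2)/\omega}\one\{\text{the root drop is the largest}\}$. It depends only on $(a,b)$.

\emph{The space.} It remains to prove separability. Fix $\eta>0$, and group the vertices with $B_N\le\eta\ell$ into classes according to their word in $\partial\U_N$. By Lemma~\ref{lem:gate}, two vertices of one class have round-trip distance at most $2+2\eta\ell$. For $N$ large, and then $k$ large, $x_1$ lies in one of $k$ fixed classes with probability close to $1$. By exchangeability, the probability that it lies in one of them and that none of $x_2,\dots,x_m$ is in the same class is at most $k/m$. Hence, almost surely,
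\[
\inf_{i\ge2}\big(D(\xi_1,\xi_i)+D(\xi_i,\xi_1)\big)=0 .
\]
Let $\mathcal S_{a,b}$ be the completion of $\{\xi_i:i\ge2\}$ for the round-trip distance, points at distance $0$ being identified. By the triangle inequality, $D$ extends continuously to it. The last display shows that $\nu$-almost every ray defines a point of $\mathcal S_{a,b}$, and this map preserves $D$. We equip $\mathcal S_{a,b}$ with the image of $\nu$. Two independent samples are almost surely dense in each other. So the measure has full support and the space does not depend on the sample.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Explicit stable weights}\label{sec:weights}

Theorem~\ref{th:main} applies to an infinite-dimensional family of weights for each $(a,b)$. Choose positive continuous functions $\varrho,\tilde\varrho$ on $[0,1)$ which behave near $1$ like multiples of $(1-w)^a$ and $(1-w)^b$. For $j\ge0$ put
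\[
\alpha_j=\int_0^1w^j\varrho(w)\,dw,\qquad\beta_j=\int_0^1w^j\tilde\varrho(w)\,dw .
\]
Normalize $\varrho$ so that $\sum j\alpha_j=1$, and then $\tilde\varrho$ so that $\sum j\beta_j(1-\alpha_j)=1$. Set $R=\sum j\beta_j$ and $\tilde X(w)=X(1/w)$.

\begin{proposition}
The following weights are positive and $(a,b)$-stable:
\[
g_k=\int_0^1\frac{-wY'(w)}{Y(w)^k}\,\varrho(w)\,dw,\qquad
\tilde g_k=\int_0^1\frac{-w\tilde X'(w)}{\tilde X(w)^k}\,\tilde\varrho(w)\,dw .
\]
\end{proposition}

\begin{proof}
We have $-wY'(w)=\sum_{j\ge0}j\beta_j(w^{-1}-w^j)>0$, and this behaves like a multiple of $(1-w)^{b-1}$ near $1$. Laplace's method gives \eqref{eq:tails}.

For $0<w<1$ and $|z|=1$ we have $|Y(z)|\le y_*<Y(w)$. By Rouch\'e's theorem, $w$ is the only zero of $z(Y(w)-Y(z))$ in the unit disk. Taking residues,
\[
\sum_{k\ge1}Y(w)^{-k}[z^{-j}]Y^{k-1}=\frac{w^j}{-wY'(w)}-\frac{\one_{j=-1}}R\qquad(j\ge-1).
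\]
For $j\ge0$, integrating gives the equation for $\alpha_j$ in \eqref{eq:system}; that for $\beta_j$ is symmetric. For $j=-1$ it gives $L=R^{-1}\sum_{j\ge0}j\alpha_j\beta_j=(R-1)/R$. So \eqref{eq:system}--\eqref{eq:tails} hold. By the last paragraph of Appendix~\ref{app:mean}, such a solution is the one which counts half-mobiles.
\end{proof}

\subsection{The limit is not symmetric}\label{sec:asym}

\begin{theorem}
Almost surely, $\mathcal S_{a,b}$ has more than one point. For every $A<\infty$,
\[
\mathbf P\big(D(\xi_2,\xi_1)>A\,D(\xi_1,\xi_2)\big)>0 .
\]
\end{theorem}

\begin{proof}
The walk of a root has jumps arbitrarily close to each of its two ends. They carry cascades of positive mass and arbitrarily small radius. So $\mathsf Z$ is not $\nu$-almost everywhere constant. Since $\mathsf D(\xi,\xi')\ge\mathsf Z(\xi')-\mathsf Z(\xi)$, this proves the first claim.

It also shows that $\kappa<1$. Otherwise Proposition~\ref{prop:contact} gives $\hat{\mathsf D}_N=0$ for all $N$, and then $\mathsf D\ge0$ forces $\mathsf Z$ to be constant.

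Fix a small $\eps>0$, let $\ell$ be large, and take $j\in[\ell,2\ell]$. Run two independent free decorated walks of opposite colors from $j$. By \eqref{eq:DL}, with probability bounded below there is a level $h\in[\eps\ell,2\eps\ell]$ from which both step down before seeing a lower label. Stop them just after the highest such step. For $K$ large, we can require the following and keep the probability bounded below:
\begin{itemize}
\item the two walks have made at most $K\ell^b$ and $K\ell^a$ steps;
\item the half-mobiles met by the white walk before it goes below $2\eps\ell$ contain at least $\ell^\omega/K$ vertices with labels at most $4\eps\ell$.
\end{itemize}
For the second point, apply Proposition~\ref{prop:casc} to the jumps which follow the first passage at $3\eps\ell$.

Complete the white walk by a walk to $0$, with a number of steps between $(\eps\ell)^b$ and $2(\eps\ell)^b$. By the local limit theorem, the free probabilities of these completions add up to at least $c\ell^{b-1}$. By \eqref{eq:E} and \eqref{eq:radius}, at least half of this mass comes from completions which see no label below $-C_0\eps\ell$, where $C_0$ does not depend on $\eps$. By \eqref{eq:law}, the probability of the completed walk under $\Pp_j$ is at least $c\ell^{1-b}$ times its free probability. Treat the black walk in the same way.

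Thus, with $\Pp_j$-probability bounded below, all labels are at least $-C_0\eps\ell$, and the two root faces have a contact enclosing at least $\ell^\omega/K$ vertices $x$ with $Z(x)\le4\eps\ell$. The enclosed labels are positive, so $v_0$ is not enclosed. The only edge leaving the enclosed region is the root edge, whose tail has label $j\ge\ell$. For these vertices,
\[
d(v_0,x)\le(4+C_0)\eps\ell,\qquad d(x,v_0)\ge(1-4\eps)\ell .
\]

Under $\Pp_j$, both $V/\ell^\omega$ and the number of edges of drop at least $\ell$ are tight. Summing over $j$, the maps above with $V\le K'\ell^\omega$ have $\W$-mass at least $c\ell^{-\omega-2}$ when $K'$ is large. By Proposition~\ref{prop:large}, they have probability bounded below under the law of $\mathsf M_n$ with $n=\lfloor\ell^\omega/K\rfloor$. If $x$ is uniform, then $v_0$ and $x$ are independent uniform vertices. Theorem~\ref{th:main} now gives the result when $\eps$ is small enough.
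\end{proof}

\subsection{The limit is totally disconnected}

\begin{theorem}
Almost surely, any two distinct points of $\mathcal S_{a,b}$ are separated by a set which is open and closed for the round-trip distance.
\end{theorem}

\begin{proof}
Put $\delta_N(\xi,\xi')=\hat{\mathsf D}_N(\xi,\xi')+\hat{\mathsf D}_N(\xi',\xi)$. On the sample, these pseudo-metrics increase to the round-trip distance of $\mathsf D$. They are thus equicontinuous, so they extend to $\mathcal S_{a,b}$ and converge everywhere. If $\xi\ne\xi'$, choose $N$ with $\delta_N(\xi,\xi')>0$. The function $\delta_N(\xi,\cdot)$ is continuous and, by Lemma~\ref{lem:dN}, takes finitely many values. Its zero set is the required set.
\end{proof}

\section{Conclusion}\label{sec:end}

When the faces of both colors are large, Eulerian maps have a universal scaling limit which retains their orientation. Its distances are read from a single cascade through the finite minimization problems \eqref{eq:chain}.

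The convergence concerns distances between typical vertices, in maps whose size is confined to a window. We have not treated a fixed number of vertices, which calls for a local limit theorem for the volume. Nor have we treated a topology which takes exceptional vertices into account.

The range $a,b<2$, $a+b\ge3$ is also left open. There the series \eqref{eq:w} below diverges. For $a+b>3$ we expect the cycles of Section~\ref{sec:two} to pass through microscopic faces, so that another approximation of the distance would be needed. Finally, it would be interesting to know whether the integrable structure of \cite{BEGO} gives the joint law of $D(\xi_1,\xi_2)$ and $D(\xi_2,\xi_1)$.

\appendix

\section{Proof of Proposition~\ref{prop:walk}}\label{app:walk}

The steps $\Delta$ are centered, bounded below, and have a tail of index $b$. Hence $1\le\E e^{-t\Delta}\le e^{Ct^b}$ for $0\le t\le2$. The local limit theorem gives $\sup_ip_n(i)\le C\br n^{-1/b}$, which is \eqref{eq:E} for $\gamma=0$ and $j\le0$.

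Let $j>0$, and cut the walk into two halves. If $S_n=-j$, one half has increment at most $-j/2$. By Markov's inequality with $t=2/y$, this has probability at most $Ce^{-j/y}$. The other half must then take a prescribed value. This proves \eqref{eq:E} for $\gamma=0$.

In general $G\le G'+G''$, where $G'$ and $G''$ refer to the two halves, and it suffices to treat one of them. Let $m$ be its length. The case $\gamma=0$, applied to the other half, gives
\[
\E[G'^\gamma;\,S_n=-j]\le C\br n^{-1/b}e^{-j/y}\,\E[G'^\gamma e^{-S_m/y}]\le C\br n^{-1/b}e^{-j/y}\,\hat\E[G'^\gamma].
\]
Under $\hat\E$ the steps are independent, with law proportional to $\mu(i)e^{-i/y}$. They satisfy $|\hat\E\Delta|\le Cy^{1-b}$, and $\hat\E\br\Delta^q\le C_qy^{q-b}$ for $q>b$. As $m\le y^b$, the inequalities of Rosenthal and Doob give $\hat\E[G'^\gamma]\le Cy^\gamma$. This proves \eqref{eq:E}.

For \eqref{eq:node}, combine \eqref{eq:law}, \eqref{eq:tails} and \eqref{eq:E}, taken at $y=k^{1/b}$, with the elementary bound
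\begin{equation}\label{eq:sum}
\sum_{k\ge1}k^{-1-t/b}e^{-j/k^{1/b}}\le C\br j^{-t}\qquad(t>0,\ j\ge-2).
\end{equation}
The relevant value is $t=1+a-\theta>0$. On the event $s_u\le y$, the additional factor $k^{\gamma/b}$ is at most $y^\gamma$. For a labeled node, $G_u$ is geometric and has all moments. \qed

\section{Proof of Proposition~\ref{prop:mean}}\label{app:mean}

We use only \eqref{eq:system}--\eqref{eq:tails}. Put
\[
K(s)=\sum_k(k-1)g_k[z^{-s}]Y^{k-2},\qquad \tilde K(s)=\sum_k(k-1)\tilde g_k[z^{s}]X^{k-2}.
\]
The nonzero entries of $M$ are $M(\bullet_{-1},\circ_{-1})=LR$ and
\[
M(\circ_j,\bullet_i)=\frac{\beta_iK(i+j)}{\alpha_j}\quad(i,j\ge-1),\qquad
M(\bullet_j,\circ_i)=\frac{\alpha_i\tilde K(i+j)}{\beta_j}\quad(i,j\ge0).
\]
By \eqref{eq:E}, \eqref{eq:sum} and the local limit theorem, $K(s)\asymp\br s^{b-a-1}$ and $\tilde K(s)\asymp\br s^{a-b-1}$.

\emph{Solving the linear equation.} Let $\epsilon\in\{0,1\}$, and let $(w_m)_{m\in\mathbb Z}$ be a bounded positive sequence such that
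\begin{equation}\label{eq:rec}
\begin{aligned}
w_m&=\sum_{i\ge0}i\alpha_i\,w_{m+i+1}+\epsilon\one_{m=0}&&(m\le0),\\
w_m&=R^{-1}\sum_{i\ge0}i\beta_i\,w_{m-i-1}+\epsilon\one_{m=0}&&(m\ge0).
\end{aligned}
\end{equation}
Define $B_{-1}=Rw_0$ and
\[
A_j=\sum_{i\ge j}i\alpha_iw_{i-j}\quad(j\ge-1),\qquad B_j=\sum_{i>j}i\beta_iw_{j-i}\quad(j\ge0).
\]
By \eqref{eq:rec}, we have $A_{-1}=w_0/R-\epsilon$ and
\[
\sum_{j\ge-1}B_jz^j=-zY'(z)\sum_{m\ge0}w_mz^m,\qquad
\sum_{j\ge0}A_jz^{-j}=zX'(z)\sum_{m<0}w_mz^m .
\]
Multiply the first identity by $(k-1)g_kY^{k-2}$, so that the derivative of $Y^{k-1}$ appears. Extract the coefficient of $z^{-j}$ and sum over $k$. By \eqref{eq:system},
\[
\sum_{i\ge-1}K(i+j)B_i=A_j\qquad(j\ge-1).
\]
In the same way, $\sum_{i\ge0}\tilde K(i+j)A_i=B_j$ for $j\ge0$. Hence the positive function defined by $F(\circ_j)=A_j/(R\alpha_j)$ and $F(\bullet_j)=B_j/(R\beta_j)$ satisfies
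\[
F=\epsilon\one_{\bullet_{-1}}+MF .
\]

\emph{Two solutions.} By \eqref{eq:crit}, $w\equiv1$ solves \eqref{eq:rec} with $\epsilon=0$. This gives a function $F_0\asymp\br j^2$ with $MF_0=F_0$.

For $\epsilon=1$, let $u_n$ and $\tilde u_n$ be the renewal sequences of the laws giving mass $i\alpha_i$ and $i\beta_i/R$ to the integer $i+1$, for $i\ge0$. Set them to $0$ for $n<0$. The strong renewal theorem \cite{Don} states that a law on the positive integers with masses $\sim ck^{-1-\gamma}$, $0<\gamma<1$, has renewal sequence $\sim\frac{\gamma\sin\pi\gamma}{\pi c}n^{\gamma-1}$. Thus $u_n\sim Un^{a-2}$ and $\tilde u_n\sim\tilde Un^{b-2}$, where
\[
U=\frac{(a-1)\sin\pi(a-1)}{\pi c_1},\qquad \tilde U=\frac{R(b-1)\sin\pi(b-1)}{\pi c_2}.
\]
Because $a+b<3$, the series
\begin{equation}\label{eq:w}
w_m=\sum_nu_n\tilde u_{n+m}
\end{equation}
converges. The two renewal equations give \eqref{eq:rec} with $\epsilon=1$. Let $F_1$ be the corresponding function. With $\mathrm B$ the beta function, Riemann sums give, as $m,j\to+\infty$,
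\[
w_m\sim U\tilde U\,\mathrm B(a-1,3-a-b)\,m^{a+b-3},
\]
\[
F_1(\circ_j)\sim\frac{U\tilde U}R\,\mathrm B(a-1,3-a-b)\,\mathrm B(a+b-2,2-b)\,j^\omega=\frac{c_*j^\omega}{a-1}.
\]
Symmetrically, $F_1(\bullet_j)\sim c_*j^\omega/(b-1)$.

\emph{Contraction.} Write $\theta=s\omega+2(1-s)$ with $0<s<1$, and take $f_\theta=F_1^sF_0^{1-s}$. Given a type $\sigma$, draw $\sigma'$ with probability $M(\sigma,\sigma')F_0(\sigma')/F_0(\sigma)$. Let $\tau$ be the ratio of the values of $F_1/F_0$ at $\sigma'$ and at $\sigma$. Then
\[
Mf_\theta(\sigma)/f_\theta(\sigma)=\E\tau^s,\qquad \E\tau=MF_1(\sigma)/F_1(\sigma)\le1 .
\]
For $\sigma=\bullet_{-1}$ the last inequality is strict, so $\E\tau^s<1$. For the other types, recall that $F_1/F_0\asymp\br j^{\omega-2}$. So $\tau\le1/2$ as soon as the drop of $\sigma'$ exceeds a large fixed multiple of $\br j$. By the estimates on $K$ and $\tilde K$, this has probability bounded below uniformly in $\sigma$. Since $\tau^s\le1+s(\tau-1)-c\one_{\tau\le1/2}$, we obtain \eqref{eq:lyap}.

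\emph{Identification.} By \eqref{eq:lyap}, the branching process has a finite mean number of nodes, and $M^nF_1\le CM^nf_\theta\to0$. Therefore $F_1=\sum_nM^n\one_{\bullet_{-1}}=\phi$. Finally, the process produces each finite half-mobile with probability equal to its weight divided by $\alpha_j$ or $\beta_j$. As it is almost surely finite, any positive solution of \eqref{eq:system}--\eqref{eq:tails} gives the total weights of the half-mobiles. \qed

\begin{thebibliography}{BEGO}

\bibitem[AB]{AB} M. Albenque and J. Bouttier, \emph{The slice decomposition of planar hypermaps}, arXiv:2509.06850.

\bibitem[BCR]{BCR} J. Bertoin, N. Curien and A. Riera, \emph{Self-similar Markov trees and scaling limits}, arXiv:2407.07888.

\bibitem[BDG]{BDG} J. Bouttier, P. Di Francesco and E. Guitter, \emph{Planar maps as labeled mobiles}, Electron. J. Combin. 11 (2004), R69.

\bibitem[BEGO]{BEGO} M. Berg\`ere, B. Eynard, E. Guitter and S. Oukassi, \emph{Counting mobiles by integrable systems}, arXiv:2312.08196.

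\bibitem[BFG]{BFG} J. Bouttier, \'E. Fusy and E. Guitter, \emph{On the two-point function of general planar maps and hypermaps}, arXiv:1312.0502.

\bibitem[BG]{BG} J. Borga and E. Gwynne, \emph{Directed distances in bipolar-oriented triangulations: exact exponents and scaling limits}, arXiv:2510.26123.

\bibitem[BGS]{BGS} J. Borga, E. Gwynne and O. Sol\'e-Pi, \emph{Tightness of longest directed path distances in bipolar-oriented planar maps}, arXiv:2612.18917.

\bibitem[BGT]{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem[BGW]{BGW} J. Borga, E. Gwynne and Y. Wang, \emph{Universality of directed distances in bipolar-oriented planar maps}, arXiv:2612.18916.

\bibitem[Car]{Car} A. Carrance, \emph{Convergence of Eulerian triangulations}, Electron. J. Probab. 26 (2021).

\bibitem[CCM]{CCM} L. Chen, N. Curien and P. Maillard, \emph{The perimeter cascade in critical Boltzmann quadrangulations decorated by an $O(n)$ loop model}, Ann. Inst. Henri Poincar\'e D 7 (2020).

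\bibitem[CMR]{CMR} N. Curien, G. Miermont and A. Riera, \emph{The scaling limit of planar maps with large faces}, arXiv:2501.18566.

\bibitem[Don]{Don} R. A. Doney, \emph{One-sided local large deviation and renewal theorems in the case of infinite mean}, Probab. Theory Related Fields 107 (1997), 451--465.

\bibitem[FFS]{FFS} P. J. Fitzsimmons, B. Fristedt and L. A. Shepp, \emph{The set of real numbers left uncovered by random covering intervals}, Z. Wahrsch. Verw. Gebiete 70 (1985).

\bibitem[GPW]{GPW} A. Greven, P. Pfaffelhuber and A. Winter, \emph{Convergence in distribution of random metric measure spaces}, Probab. Theory Related Fields 145 (2009).

\bibitem[LG]{LG} J.-F. Le Gall, \emph{Uniqueness and universality of the Brownian map}, Ann. Probab. 41 (2013).

\bibitem[LGM]{LGM} J.-F. Le Gall and G. Miermont, \emph{Scaling limits of random planar maps with large faces}, Ann. Probab. 39 (2011).

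\bibitem[Lig]{Lig} T. M. Liggett, \emph{An invariance principle for conditioned sums of independent random variables}, J. Math. Mech. 18 (1968).

\bibitem[Mi09]{Mi09} G. Miermont, \emph{Tessellations of random maps of arbitrary genus}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 725--781.

\bibitem[Mi13]{Mi13} G. Miermont, \emph{The Brownian map is the scaling limit of uniform random plane quadrangulations}, Acta Math. 210 (2013).

\bibitem[vBE]{vBE} B. von Bahr and C.-G. Esseen, \emph{Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$}, Ann. Math. Statist. 36 (1965).

\end{thebibliography}

\end{document}
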